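\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemme}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{propo}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Critical contact process in a static random environment]{Extinction of the critical contact process in a static random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the contact process on $\Zd$ with i.i.d.\ rates that do not change in time. For $d=1$, we prove that survival is an open condition on the law of the rates, whatever the strength of the disorder. Hence the critical process dies out and the survival probability is continuous. For $d\ge2$, we prove that the critical process dies out as soon as its lifetime in a box of side $L$ exceeds $\exp(L^\alpha)$, for some $\alpha>0$, with non-vanishing probability. Such a lower bound is predicted for $d=2,3$, and it is automatic when the logarithm of the recovery rate has an infinite moment of some order.
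\end{abstract}

\maketitle

\section{Introduction}

\subsection{The contact process in a static random environment}

Each site $x\in\Zd$ receives a recovery rate $\delta_x$, and each nearest-neighbor edge $e$ receives an infection rate $J_e$. The family $\omega$ of all these rates is the environment. Given $\omega$, the process evolves as follows:
\begin{itemize}
\item an infected site $x$ becomes healthy at rate $\delta_x$;
\item an infected site $x$ infects each neighbor $z$ at rate $J_{\{x,z\}}$.
\end{itemize}
We write $P_\omega$ for its law. The rates are independent, the $\delta_x$ have a common law, and so do the $J_e$. We call $\gamma$ this pair of laws, and we write $\P^\gamma$, or simply $\P$, for the annealed probability. Throughout, we assume that for some $\kappa\in(0,1)$,
\begin{equation}\label{hyp}
0<\delta_x\le\kappa^{-1}\quad\text{and}\quad\kappa\le J_e\le\kappa^{-1}\quad\text{almost surely.}
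\end{equation}
The recovery rates may be arbitrarily small.

We say that $\gamma$ \emph{survives} if the infection started from the origin lasts forever with positive $\P^\gamma$-probability. We say that $\gamma$ is \emph{stable} if, for every sequence $(\gamma_k)$ converging weakly to $\gamma$ and satisfying \eqref{hyp} with a common constant, $\gamma_k$ survives for all large $k$.

Let $\gamma^\lambda$ be obtained from $\gamma$ by multiplying the infection rates by $\lambda$, and set
$$\lambda_c=\inf\{\lambda>0:\ \gamma^\lambda\text{ survives}\}.$$
Comparison with the homogeneous process gives $\lambda_c<\infty$. If $\lambda_c>0$, the law $\gamma^{\lambda_c}$ is not stable. So, to prove extinction at the critical point, it is enough to show that survival implies stability. This also covers the critical value of any other parameter on which the law depends continuously.

\subsection{Earlier work and results}

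Bezuidenhout and Grimmett~\cite{BG} proved that the homogeneous critical contact process dies out. Their method has been adapted to environments that are renewed in time. Steif and Warfheimer~\cite{SW} treated a randomly evolving environment. Garet and Marchand~\cite{GM13} treated the branching random walk in a space-time i.i.d.\ environment, and so proved a conjecture of Comets and Yoshida~\cite{CY}. In these models, a block that is used at a later time sees fresh randomness.

This is no longer true in a static environment. For that model, conditions for survival or extinction were given by Bramson, Durrett and Schonmann~\cite{BDS}, Liggett~\cite{L92}, Andjel~\cite{An}, Klein~\cite{Kl}, and Newman and Volchan~\cite{NV}. Garet and Marchand~\cite{GM12} proved a shape theorem when all the rates are supercritical, and described an analogue of the Bezuidenhout--Grimmett result as the hardest part of the general problem. Chen and Yao~\cite{ChY,YC} carried out a block construction in half-spaces of dimension at least two, where each block can be placed on new ground; see also~\cite{Yao}. The recent proof that critical Bernoulli percolation has no infinite cluster (see~\cite{KN,Go}) rests on an inequality for independent edges, whereas here all the marks above a given site are correlated. To our knowledge, no published result covers the critical process in a static environment on the whole lattice.

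Our first theorem settles the question on the line.

\begin{theorem}\label{th1}
Let $d=1$ and assume \eqref{hyp}. If $\gamma$ survives, then $\gamma$ is stable. Consequently, the critical process dies out, and $\lambda\mapsto\P^{\gamma^\lambda}(\mathrm{survival})$ is continuous.
\end{theorem}

For a finite set $U$, consider the process restricted to $U$ and started with every site of $U$ infected. Its \emph{lifetime} $T(U)$ is the median of its extinction time under $P_\omega$; this is a function of $\omega$. Set $\Lambda_L=\{-L,\dots,L\}^d$.

\begin{theorem}\label{th2}
Let $d\ge2$ and assume \eqref{hyp}. Suppose that $\gamma$ survives and that, for some $\alpha>0$,
\begin{equation}\label{act}
\limsup_{L\to\infty}\P^\gamma\big(T(\Lambda_L)\ge\exp(L^\alpha)\big)>0.
\end{equation}
Then $\gamma$ is stable. Consequently, if \eqref{act} holds at $\lambda_c$, the critical process dies out.
\end{theorem}

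At the critical point, the strong-disorder renormalization picture and simulations predict that $\log T(\Lambda_L)$ grows like a positive power of $L$ when $d\le3$~\cite{HIV,VFM,Vo}. Theorem~\ref{th2} shows that this \emph{activated scaling} is incompatible with critical survival. For the following class of laws, \eqref{act} can be checked directly.

\begin{coro}\label{cor}
Let $d\ge2$ and assume \eqref{hyp}. If $\E[(\log^+(1/\delta_0))^q]=\infty$ for some $q>0$, then the critical process dies out.
\end{coro}

\begin{proof}
There are arbitrarily large $s$ with $\P(\delta_0<e^{-s})\ge s^{-q-1}$. For such an $s$, let $L=\lceil s^{(q+1)/d}\rceil$. With probability at least $1-1/e$, some site of $\Lambda_L$ has a recovery rate smaller than $e^{-s}$, and then $T(\Lambda_L)\ge e^s\log2$. So \eqref{act} holds for every $\lambda$, with any $\alpha<d/(q+1)$.
\end{proof}

This class contains laws with a genuine phase transition: by~\cite{Kl}, $\lambda_c>0$ as soon as $\log^+(1/\delta_0)$ has a finite moment of sufficiently high order. For $d\ge2$ and recovery rates bounded away from zero, we do not prove \eqref{act} at $\lambda_c$, so in that case our result is conditional.

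\subsection{Strategy of the proofs}

As in~\cite{BG,GM13}, we look for a condition which involves only a finite box, follows from survival, and implies survival. The use of fully infected seeds and of the FKG inequality to steer them comes from~\cite{BG}; see also~\cite{L99}. A static environment creates a different obstacle in each of our two settings.

On the line, a bad block can never be avoided, and the time needed to cross it may be exponential in its length. It is therefore not enough that blocks be good with high probability. We compare the lifetime of an interval with the time needed to cross a much longer one. Survival forces their ratio to tend to infinity at every large scale. Lifetimes multiply when intervals are joined, and this turns a large ratio into a large ratio of \emph{logarithms}. That margin is enough to absorb the bad blocks.

In higher dimension, bad blocks can be avoided, but the place where a new seed appears depends on the environment, and nothing guarantees that it is a favorable place. We measure the cost of moving the infection to a prescribed site. Either the process stays alive long enough to pay this cost, and we obtain a block event, or the cost grows more slowly than any power of the distance. In the second case, the long lifetimes given by \eqref{act} pay for it.

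\section{Notations and FKG inequality}

We use the graphical construction~\cite{L99}. Given $\omega$, the line above $x$ carries recovery marks at rate $\delta_x$, and each oriented edge $(x,z)$ carries arrows at rate $J_{\{x,z\}}$. These Poisson processes are independent. A \emph{path} moves up in time, may follow arrows, and avoids recovery marks. We write $(x,s)\to(z,t)$ if a path joins these points. The process restricted to $U$ uses only the paths that stay in $U$.

Under $P_\omega$, the law of the marks is invariant under time translations. It is also invariant under the reversal of time and of all arrows. Under $\P$, it is moreover invariant under the symmetries of $\Zd$.

An event is increasing if it is preserved by adding arrows and by removing recovery marks.

\begin{lemme}\label{FKG}
If $A$ and $B$ are both increasing, or both decreasing, then $\P(A\cap B)\ge\P(A)\P(B)$. In particular, if a union of at most $k$ increasing events has probability at least $1-\epsilon$, one of them has probability at least $1-\epsilon^{1/k}$.
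\end{lemme}

\begin{proof}
Harris' inequality for Poisson processes gives $P_\omega(A\cap B)\ge P_\omega(A)P_\omega(B)$. The two factors are monotone in the same direction in the independent variables $J_e$ and $-\delta_x$. A second application of Harris' inequality gives the first claim. The second follows by applying the first to the complements.
\end{proof}

A \emph{seed} at $x$ is a fully infected box $x+\Lambda_n$. If $\gamma$ survives, then by ergodicity some site almost surely has infinite progeny, so that
\begin{equation}\label{seed}
\lim_{n\to\infty}\P(\text{the process started from $\Lambda_n$ dies out})=0.
\end{equation}
By \eqref{hyp}, for every $k$ there is $c(k)>0$, depending only on $k$ and $\kappa$, with the following property. If $B$ is connected, $|B|\le k$, $x\in B$ and $1\le t\le2$, then
\begin{equation}\label{local}
P_\omega\big((x,0)\to(z,t)\text{ inside $B$ for every }z\in B\big)\ge c(k).
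\end{equation}

We often use the following consequence of the strong Markov property. Suppose that trials of duration at most $\sigma$ are launched at stopping times at least $\sigma$ apart, and that each has conditional success probability at least $q$. Then
\begin{equation}\label{trials}
P_\omega(\text{at least $N$ trials are launched and all of them fail})\le(1-q)^N.
\end{equation}

\section{The local condition on the line}

In this section $d=1$, intervals are sets of integers, and $I_L=\{1,\dots,L\}$.

\subsection*{Outline of proof}

Let $I=[a,b]$ with $a<b$. A \emph{vertical crossing} of $I\times[s,t]$ is a path inside $I$ from time $s$ to time $t$. A \emph{rightward crossing} is a path inside $I\times[s,t]$ from $\{a\}\times[s,t]$ to $\{b\}\times[s,t]$. Leftward crossings are defined in the same way. By time reversal, they have the same $P_\omega$-probability as rightward ones.

The lifetime $T(I)$ is the time $t$ at which a vertical crossing of $I\times[0,t]$ has $P_\omega$-probability $1/2$. We define the \emph{crossing time} $H(I)$ in the same way with rightward crossings. Both probabilities come from absorption times of finite Markov chains, so they are strictly monotone in $t$ and jointly continuous in $t$ and the rates. Hence $T(I)$ and $H(I)$ are continuous functions of the rates inside $I$. Both are non-decreasing in $I$. Set
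$$p(L,y)=\P\big(T(I_L)\le e^{20y}\big)+\P\big(H(I_{2L})\ge e^y\big),\qquad p_0=10^{-5}.$$
Theorem~\ref{th1} follows from the next two statements.

\begin{propo}\label{nec}
If $\gamma$ survives, there are arbitrarily large $y$ such that $p(L,y)<p_0$ for some $L\ge2$.
\end{propo}

\begin{propo}\label{suff}
There is $y_1$, depending only on $\kappa$, such that $\gamma$ survives whenever $p(L,y)<p_0$ for some $L\ge2$ and $y\ge y_1$.
\end{propo}

We first collect three estimates that hold for every law. We then prove the two propositions. Gluing of planar crossings is classical for oriented percolation~\cite{Du,DTT}, and Proposition~\ref{suff} is a multiscale argument in the spirit of~\cite{BDS,KSV}.

\subsection{Lifetimes and crossing times}

Fix $\omega$. Disjoint time intervals carry independent marks, so for $k\ge1$ and $\sigma>0$,
\begin{align}
P_\omega\big(\text{no rightward crossing of }I\times[0,kH(I)]\big)&\le2^{-k},\label{hor}\\
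P_\omega\big(\text{no vertical crossing of }I\times[0,\sigma]\big)&\le2\sigma/T(I).\label{ver}
\end{align}
For \eqref{ver}, we may assume that $\sigma<T(I)/2$. Let $j=\lfloor T(I)/\sigma\rfloor$. A vertical crossing of duration $j\sigma$ contains $j$ vertical crossings of duration $\sigma$, in disjoint time intervals. Each of these therefore has probability at least $2^{-1/j}\ge1-2\sigma/T(I)$.

Two nearest-neighbor paths cannot exchange their order without meeting. This gives the following gluing rule:
\begin{itemize}
\item[(G)] If $v$ and $v'$ are vertical crossings of $I\times[s,t]$, and this rectangle has both a rightward and a leftward crossing, then a path inside $I$ joins the start of $v$ to the end of $v'$.
\end{itemize}
Indeed, this is clear if $v$ and $v'$ meet. Otherwise one of them stays to the left of the other, and one of the two horizontal crossings meets $v$ and later meets $v'$.

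\begin{lemme}\label{glue}
For every $n\ge2$ there is $E_n>0$ such that the following holds for all $\omega$, all $\tau>0$ and all $E\ge E_n$.
\begin{itemize}
\item[(i)] Suppose that $I$ is the union of $n$ consecutive disjoint intervals $B_1,\dots,B_n$, with $T(B_i)\ge\tau e^E$ and $H(B_i\cup B_{i+1})\le\tau$ for all $i$. Then $H(I)\le n(n+2)\tau$.
\item[(ii)] Suppose that $H(I)\le\tau$ and that $I$ contains $n$ disjoint intervals of lifetime at least $\tau e^E$. Then $T(I)\ge\tau e^{nE/2}$.
\end{itemize}
\end{lemme}

\begin{proof}
In both parts we cut time into slabs of duration $k\tau$.

(i) Take $k=n+2$. For $1\le i<n$, ask for a rightward crossing of $B_i\cup B_{i+1}$ in slab $i$, and for a vertical crossing of $B_{i+1}$ through slabs $i$ and $i+1$. This vertical crossing meets the $i$-th horizontal crossing, and later the next one. So these paths contain a rightward crossing of $I$ within $n$ slabs. By \eqref{hor} and \eqref{ver}, one of them is missing with probability at most $n2^{-k}+4nke^{-E}$, which is less than $1/2$ for large $E$.

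(ii) Take $k=\lceil2nE\rceil$ and $N=\lceil e^{nE/2}\rceil$. For $1\le j\le N$, ask for both horizontal crossings of $I$ in slab $j$, and for a vertical crossing of $I$ through slabs $j$ and $j+1$. The $n$ intervals give $n$ independent chances for the latter. By (G), these paths contain a vertical crossing of $I$ through $N$ slabs. One of them is missing with probability at most
$$N\big(2^{1-k}+(4ke^{-E})^n\big),$$
which is less than $1/2$ for large $E$.
\end{proof}

The next lemma controls the tail of the crossing time. It is useful only on the scale of $\log H$, which is why we shall need a margin on that scale.

\begin{lemme}\label{tail}
There is $y_0$, depending only on $\kappa$, such that for all $L\ge2$ and $y\ge y_0$,
$$\P\big(H(I_L)\ge e^{5y}\big)\le\P\big(H(I_L)\ge e^y\big)^2.$$
\end{lemme}

\begin{proof}
Call an interval a \emph{barrier} if it has at least two sites and its crossing time is at least $e^y$. Suppose that $[x,z]$, with $x<z$, is not a barrier. A rightward crossing of $[x,z]$ uses a last arrow from $x$ to $x+1$, and the mean number of such arrows during $[0,e^y]$ is at most $e^y/\kappa$. Hence
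\begin{equation}\label{shot}
P_\omega\big((x+1,0)\to\{z\}\times[0,e^y]\text{ inside }[x+1,z]\big)\ge\kappa e^{-y}/2.
\end{equation}

Suppose that $H(I_L)\ge e^{5y}$, and let $b$ be the smallest integer such that $[1,b]$ is a barrier. We claim that $[b+1,L]$ is a barrier too. If it is not, we travel from $1$ to $L$ through $2$, $b-1$ and $b+2$. We use \eqref{shot} on $[1,b-1]$ and on $[b+1,L]$, and \eqref{local} for the remaining steps; if one of these intervals has fewer than two sites, \eqref{local} covers that part as well. This shows that $(1,0)$ infects $L$ inside $I_L$ before time $2e^y+2$ with probability at least $ce^{-2y}$, where $c=c(\kappa)>0$. Repeating the attempt in disjoint time intervals gives $H(I_L)\le Ce^{3y}$, a contradiction for large $y$.

The event $\{b=j\}$ depends only on the rates inside $[1,j]$. It is independent of the event that $[j+1,L]$ is a barrier, whose probability is at most $\P(H(I_L)\ge e^y)$. Summing over $j$ gives the result.
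\end{proof}

\subsection{Some properties of the surviving process}

In this subsection and the next one, $\gamma$ survives. For $\ell>2n$, consider the process started from $[-n,n]$ and restricted to $[-2\ell,2\ell]$. Let $S$ be the set of times at which $[\ell-n,\ell+n]$ is fully infected.

\begin{lemme}\label{step}
For every $\epsilon>0$, there is $n$ such that $\P(S=\varnothing)\le\epsilon$ for all large $\ell$.
\end{lemme}

\begin{proof}
By \eqref{seed}, choose $n$ such that the process started from $[-n,n]$ dies out with probability less than $\epsilon^2/4$. For $m>n$, let $N^\pm_m$ be the number of intervals $[j,j+1)$, $j\in\N$, during which the process restricted to $[-m,m]$ visits $\pm m$. Let $\mathcal F_m$ be generated by $\omega$ and by the marks inside $[-m,m]$.

Fix $k$. On $\{N_m^++N_m^-\le2k\}$, the conditional probability given $\mathcal F_m$ that the infection never leaves $[-m,m]$ is at least $e^{-2k/\kappa}$. If it never leaves, it dies out. By L\'evy's zero--one law, on the event of survival we thus have $N_m^++N_m^->2k$ for all large $m$. By Lemma~\ref{FKG} and symmetry, for large $m$,
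$$\P(N_m^+\le k)^2\le\P(N_m^++N_m^-\le2k)\le\epsilon^2/4.$$

Take $m=\ell-n$. If $N_m^+>k$, the site $m$ is infected at $k/2$ or more stopping times that are at least one unit apart. By \eqref{local}, each of them leads to a full infection of $[m,m+2n]$ with conditional probability at least $c(2n+1)$. By \eqref{trials},
$$\P(S=\varnothing)\le\epsilon/2+(1-c(2n+1))^{k/2},$$
and it remains to take $k$ large.
\end{proof}

Let $t(L)$ and $h(L)$ be the smallest medians of $T(I_L)$ and $H(I_L)$ under $\P$. Both are non-decreasing in $L$.

\begin{lemme}\label{ratio}
For every integer $M\ge1$, we have $t(L)/h(ML)\to\infty$ as $L\to\infty$.
\end{lemme}

\begin{proof}
Fix an integer $K>6M$, and $\epsilon>0$ with $2K^2\sqrt\epsilon<1/4$. Take $n$ and $\ell$ as in Lemma~\ref{step}. The function $\tau\mapsto\P(S\cap[0,\tau]=\varnothing)$ is continuous, and decreases from $1$ to a limit at most $\epsilon$. Choose $\tau$ where it equals $\sqrt\epsilon$. By Lemma~\ref{FKG},
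$$\P\big(S\cap[\tau,\infty)=\varnothing\big)\le\frac{\P(S=\varnothing)}{\P(S\cap[0,\tau]=\varnothing)}\le\sqrt\epsilon.$$
So a seed can produce a seed at distance $\ell$ before time $\tau$ (an \emph{early step}), and it can also produce one after time $\tau$ (a \emph{late step}). Each kind of step has annealed failure probability at most $\sqrt\epsilon$, from any position and in either direction.

Consider $K$ successive early steps from $0$ to $K\ell$. Consider also $K^2$ successive late steps, back and forth between $0$ and $\ell$. All the seeds have deterministic positions. Let $f(\omega)$ be the sum of the $P_\omega$-probabilities of failure of these steps. Then $\E f<1/4$, so $\P(f<1/2)>1/2$. When $f<1/2$, the strong Markov property under $P_\omega$ gives
$$H([n,K\ell-n])\le K\tau\quad\text{and}\quad T([-2\ell,3\ell])\ge K^2\tau.$$
Therefore $t(5\ell+1)\ge Kh((K-1)\ell)$ for all large $\ell$. With $\ell=\lfloor(L-1)/5\rfloor$, we get $t(L)\ge Kh(ML)$ for all large $L$.
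\end{proof}

\subsection{From survival to the local condition}

We now improve Lemma~\ref{ratio} from a large ratio to a large power. The point is that Lemma~\ref{ratio} holds at all large scales, so the crossing time can never catch up with the lifetime of the previous scale.

\begin{lemme}\label{power}
For all integers $K,M\ge1$, there are arbitrarily large $y$ such that $t(L)\ge e^{Ky}$ and $h(ML)\le e^y$ for some $L\ge2$.
\end{lemme}

\begin{proof}
Take $n=4K+10$. We may assume that $M\ge40n$. By Lemma~\ref{ratio}, there is $L_0$ such that for all $L\ge L_0$,
\begin{equation}\label{both}
t(L)\ge e^{E_n}h(ML)\quad\text{and}\quad t(L)\ge h(4nML).
\end{equation}
Fix $L\ge L_0$ and set $\tau=h(ML)$. Since $I_{ML}$ contains ten disjoint translates of $I_{4nL}$,
$$\P(H(I_{4nL})\le\tau)\ge2^{-1/10}>0.9.$$
The interval $I_{4nL}$ consists of $4n$ translates of $I_L$. Each of them, independently, has lifetime at least $t(L)$ with probability at least $1/2$. By Chebyshev's inequality, at least $n$ of them do, with probability at least $1-1/n\ge0.9$. Lemma~\ref{glue}(ii) now gives
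\begin{equation}\label{mult}
t(4nL)\ge\tau\,\big(t(L)/\tau\big)^{n/2}.
\end{equation}

Set $L_k=(4n)^kL_0$, $x_k=\log h(ML_k)$ and $g_k=\log t(L_k)-x_k>0$. The second inequality in \eqref{both}, and \eqref{mult}, read
$$x_{k+1}\le x_k+g_k,\qquad x_{k+1}+g_{k+1}\ge x_k+\tfrac n2g_k.$$
Hence $g_{k+1}\ge(n/2-1)g_k$. It follows that $g_k\to\infty$ and that
$$x_0\le x_k\le x_0+\sum_{j<k}g_j\le x_0+\frac{g_k}{2K}.$$
For large $k$, the values $L=L_k$ and $y=(x_k+g_k)/K$ have the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nec}]
Choose $m$ with $2^{-m}\le p_0/3$, then a multiple $M$ of $2m$ with $1-2^{-2m/M}\le p_0/3$. Lemma~\ref{power} with $K=50$ gives arbitrarily large $y$, and some $L$, such that $t(L)\ge e^{25y}$ and $h(ML)\le e^{y/2}$. By the independence of disjoint intervals,
$$\P\big(T(I_{mL})\le e^{20y}\big)\le2^{-m}\quad\text{and}\quad\P\big(H(I_{2mL})<e^y\big)\ge2^{-2m/M}.$$
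Thus $p(mL,y)<p_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{suff}}

Write $p=p(L,y)$. We first show that, if $y$ is large enough,
\begin{equation}\label{rec}
p(100L,10y)\le(200p)^2+(50p)^2.
\end{equation}
Cut the line into blocks of $L$ sites. Call a union of $j$ consecutive blocks \emph{regular} if each of its blocks has lifetime larger than $e^{20y}$, and each union of two adjacent blocks in it has crossing time smaller than $e^y$. This fails with probability at most $jp$. For $j\in\{50,200\}$, Lemma~\ref{glue}(i) shows that a regular union has crossing time smaller than $e^{2y}$.

Thus $\P(H(I_{200L})\ge e^{2y})\le200p$, and Lemma~\ref{tail} gives
$$\P\big(H(I_{200L})\ge e^{10y}\big)\le(200p)^2.$$
Next, apply Lemma~\ref{glue}(ii) with $n=50$, $\tau=e^{2y}$ and $E=18y$. It shows that a regular union of $50$ blocks has lifetime larger than $e^{200y}$. The two halves of $I_{100L}$ are independent, so
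$$\P\big(T(I_{100L})\le e^{200y}\big)\le(50p)^2.$$
This proves \eqref{rec}.

Assume that $p<p_0$, and set $L_k=100^kL$ and $u_k=10^ky$. By \eqref{rec} and induction, $p(L_k,u_k)\le2^{-k}p_0$. Hence, with positive probability, the environment satisfies
$$T(I_{L_k})>e^{20u_k}\quad\text{and}\quad H(I_{L_{k+1}})<e^{10u_k}\qquad\text{for all }k\ge0.$$
Fix such an environment. Set $s_k=e^{15u_k}$ and $s_{-1}=0$. For every $k\ge0$, ask for a vertical crossing $v_k$ of $I_{L_k}\times[0,s_k]$, and for both horizontal crossings of $I_{L_{k+1}}\times[s_{k-1},s_k]$. By \eqref{hor} and \eqref{ver}, the probability that one of these paths is missing is at most
$$\sum_{k\ge0}\Big(2e^{-5u_k}+2^{1-\lfloor e^{5u_k}/2\rfloor}\Big),$$
which is less than $1$ for large $y$. If none is missing, (G) joins the position of $v_k$ at time $s_{k-1}$ to the position of $v_{k+1}$ at time $s_k$, for every $k$. So an infinite path starts from $I_L\times\{0\}$. By translation invariance, $\gamma$ survives.\qed

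\subsection{Proof of Theorem~\ref{th1}}

Suppose that $\gamma$ survives and that $\gamma_k\to\gamma$, with a common constant $\kappa$ in \eqref{hyp}. Proposition~\ref{nec} gives $L$ and $y\ge y_1$ with $p(L,y)<p_0$ under $\gamma$. The two events that define $p(L,y)$ are closed conditions on finitely many rates. By the portmanteau theorem, $p(L,y)<p_0$ under $\gamma_k$ for large $k$, and Proposition~\ref{suff} shows that $\gamma_k$ survives. So $\gamma$ is stable, and the critical process dies out.

The survival probability is non-decreasing in $\lambda$ and is a decreasing limit of continuous functions, so it is right-continuous. It vanishes on $[0,\lambda_c]$. It remains to prove left-continuity at $\lambda>\lambda_c$.

Use the usual monotone coupling of the arrows, and fix $\lambda'\in(\lambda_c,\lambda)$. By ergodicity, there is $c>0$ such that, almost surely, each half-line contains infinitely many sites from which the $\lambda'$-process survives with $P_\omega$-probability at least $c$. On the event of survival, the $\lambda$-process visits an unbounded interval, hence infinitely many of these sites. By L\'evy's zero--one law, it almost surely reaches a space-time point from which an infinite $\lambda'$-path starts. The path to that point uses finitely many arrows, so it is still present for all parameters close enough to $\lambda$. Left-continuity follows.\qed

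\section{The block event in higher dimension}

In this section $d\ge2$, and $e_1,\dots,e_d$ is the canonical basis.

\subsection*{Outline of proof}

We need a block event in which the role of a seed may be played by a family of configurations that depends on the environment. Suppose that the sites of $\Zd$ carry i.i.d.\ labels, and that the label of $x$ determines $\delta_x$ and the rates of the edges $\{x,x+e_i\}$. Fix $L\ge1$ and $t^*<\infty$. For $x\in L\Zd$, let $\G_x$ be a family of non-empty subsets of $x+\Lambda_L$, determined by the labels in that box in a translation-covariant way.

For $A\in\G_x$ and $i\in\{1,2\}$, start the process from $A$ and restrict it to $x+\Lambda_{5L}$. This \emph{passage} succeeds if the process contains a member of $\G_{x+Le_i}$ at some integer time in $[1,t^*]$. Let $f_{x,i}$ be the maximum over $A\in\G_x$ of the $P_\omega$-probability of failure, with $f_{x,i}=1$ if $\G_x$ is empty.

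We say that the \emph{block condition} holds if $L$, $t^*$ and the families can be chosen so that
$$\E f_{0,1}<\eta_0\quad\text{and}\quad\E f_{0,2}<\eta_0,$$
where $\eta_0$ is the absolute constant of the next proposition.

\begin{propo}\label{block}
There is an absolute constant $\eta_0>0$ such that the block condition implies that $\gamma$ is stable.
\end{propo}

For $x,z\in U$, the \emph{cost} from $x$ to $z$ in $U$ is the smallest $y\ge1$ such that
$$P_\omega\big((x,0)\to\{z\}\times[0,e^y]\text{ inside }U\big)\ge e^{-y}.$$
Costs are subadditive, by the strong Markov property and because $e^y+e^{y'}\le e^{y+y'}$ for $y,y'\ge1$. Let $D(L)$ be the largest cost in $\Lambda_{4L}$ between two points of $\Lambda_L$. By \eqref{local}, $D(L)\le CL$. The main step is the following alternative, which does not use \eqref{act}.

\begin{propo}\label{alt}
Suppose that $\gamma$ survives and that the block condition does not hold. Then for every $\beta>0$, there are integers $m\ge2$ and $r_0\ge1$, and a constant $C$, such that
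$$\E D(L)\le CL^\beta\qquad\text{for all }L\in\{m^kr_0:\ k\ge0\}.$$
\end{propo}

We prove these two propositions, and then show that small costs together with \eqref{act} also give the block condition.

\subsection{Proof of Proposition~\ref{block}}

We first prove that $\gamma$ survives. Consider the oriented lattice with vertex set $L(\N e_1+\N e_2)$. If $\G_0\ne\varnothing$, activate the origin at time $0$ with a member of $\G_0$.

When a vertex $x$ is activated with a set $A\in\G_x$, launch from $A$ the two passages towards $x+Le_1$ and $x+Le_2$. At the first time when a passage towards a vertex succeeds, activate that vertex with a member of its family that the passage has just infected. Activation times are integer-valued stopping times. If infinitely many vertices are activated, the process started from $\Lambda_L$ survives.

Fix oriented edges $(x_j,i_j)$, $1\le j\le s$, whose starting points are at sup-distance more than $11L$ from each other. We claim that
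\begin{equation}\label{prod}
\P(\text{these $s$ passages are all launched and all fail})\le\eta_0^s.
\end{equation}
Fix the labels. For an integer $t$, let $Y_t^j=f_{x_j,i_j}$ if the $j$-th passage has not been launched by time $t$. Otherwise, let $Y_t^j$ be its conditional probability of failure given the marks up to time $t$.

For the passages launched by time $t$, the variables $Y_{t+1}^j$ are conditionally independent given the past, because they use marks in disjoint boxes. They have conditional means $Y_t^j$. For the other passages, $Y_{t+1}^j\le Y_t^j$. So $\prod_jY_t^j$ is a non-negative supermartingale. It is eventually equal to $1$ on the event in \eqref{prod}. The quenched probability of that event is therefore at most $\prod_jf_{x_j,i_j}$. These factors depend on disjoint sets of labels, which gives \eqref{prod}.

We conclude with the usual contour argument~\cite{Du}. If the set of activated vertices is finite and non-empty, its outer boundary is a dual circuit around the origin, of some length $k\ge4$. There are at most $k3^k$ such circuits. Half of the edges of the circuit cross an oriented edge that leads from an activated vertex to a vertex that is never activated. The corresponding passages were launched and failed. We can select $\lceil ck\rceil$ of them that are far enough apart for \eqref{prod}, with $c>0$ an absolute constant. So finitely many vertices are activated with probability at most
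$$\eta_0+\sum_{k\ge4}k3^k\eta_0^{\lceil ck\rceil},$$
where the first term bounds $\P(\G_0=\varnothing)$. This is less than $1$ for small $\eta_0$, and then $\gamma$ survives.

Now let $\gamma_k\to\gamma$. By Skorokhod's representation, we can enlarge the i.i.d.\ labels so that they also determine rates of law $\gamma_k$, which converge almost surely to the original ones. Keep the same families $\G_x$. A passage involves only a finite space-time box, so its failure probability is continuous in the rates. Hence $\E f_{0,i}<\eta_0$ remains true for the rates of law $\gamma_k$ when $k$ is large, and $\gamma_k$ survives.\qed

\subsection{Proof of Proposition~\ref{alt}}

Fix $\beta>0$ and $p\ge\max\{2d/\beta,\log_2(4/\eta_0),1\}$. We shall choose, in this order, a large integer $m\ge4$, a small $\epsilon>0$, a seed size $n$, and a large constant $B$. None of them depends on the scale $r$ below. By \eqref{seed}, we take $n$ such that the process started from $\Lambda_n$ dies out with probability at most $\epsilon$. Set
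$$N=(5m)^d,\qquad\epsilon'=\epsilon^{1/(2N)},\qquad c_n=c(|\Lambda_n|).$$

Let $r>n$ and $L=mr$. A \emph{cell} is a box $x+\Lambda_r$ whose center $x$ lies in $r\Zd\cap\Lambda_{2L}$. There are at most $N$ cells. Let $D_x$ be the translate of $D(r)$ to the center $x$, and let $M=\max_xD_x$. With $A(r)=\|D(r)\|_p$, we have
\begin{equation}\label{max}
\|M\|_p\le N^{1/p}A(r).
\end{equation}

Start the process from $\Lambda_n$ and restrict it to $\Lambda_L$. Its annealed probability of being alive at time $t$ is continuous in $t$ and tends to $0$. Choose $\tau$ such that
\begin{equation}\label{alive}
\P(\text{it is alive at time }\tau)=1-\sqrt\epsilon.
\end{equation}
Let $\partial\Lambda_\ell$ be the set of sites of sup-norm $\ell$. If the restricted process is dead at time $\tau$ and has not visited $\partial\Lambda_L$ before, then the unrestricted process dies out. These two events are decreasing, so Lemma~\ref{FKG} gives
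\begin{equation}\label{exit}
\P(\text{it visits $\partial\Lambda_L$ by time }\tau)\ge1-\sqrt\epsilon.
\end{equation}
Set $y=2\|M\|_p$. By Markov's inequality, $\P(M>y)\le2^{-p}\le\eta_0/4$.

\subsubsection{If $\tau\ge Be^{2y}$, the block condition holds}

Set $\sigma=\lceil e^y\rceil+2\le4e^y$. If the process is alive at time $\tau$, some cell with center in $\Lambda_L$ is occupied at $Be^y/(4N)$ or more of the times $0,\sigma,2\sigma,\dots$ in $[0,\tau]$. We say that the process \emph{lingers} in that cell. This is an increasing event. By \eqref{alive} and Lemma~\ref{FKG}, there is a deterministic center $v\in\Lambda_L$ such that the process lingers in $v+\Lambda_r$ with probability at least $1-\epsilon'$. By symmetry, the same holds for $-v$.

Suppose that $M\le y$, and fix a cell and a target site $z$ in it. From any infected site of the cell, we reach $z$ within time $e^y$ with probability at least $e^{-y}$. By \eqref{local}, we then create a seed at $z$ at an integer time with probability at least $c_n$. The whole trial lasts at most $\sigma$. By \eqref{trials}, the probability that the process lingers in the cell without creating this seed is at most
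$$\exp\big(-c_nB/(4N)\big),$$
which is at most $\epsilon'$ for large $B$.

Thus a seed at $x$ produces a seed at $x+v$, by lingering in the cell centered at $x+v$. This new seed produces a seed at $x+re_i$, by lingering in the cell centered at $x$. We apply these two moves for $x=0,re_i,\dots,(m-1)re_i$. After $2m$ moves, a seed at $0$ has produced a seed at $Le_i$. All the seeds have deterministic positions, and all the paths stay in $\Lambda_{5L}$.

Take $\G_x=\{x+\Lambda_n\}$ and $t^*=2m(\tau+\sigma)$. The strong Markov property under $P_\omega$ gives
$$\E f_{0,i}\le\P(M>y)+2m\cdot2\epsilon',$$
which is less than $\eta_0$ for small $\epsilon$.

Since we assume that the block condition fails, we have
\begin{equation}\label{short}
\log\tau\le\log B+4\|M\|_p\qquad\text{for every }r>n.
\end{equation}

\subsubsection{A recursion for the costs}

Let $\ell\in\{r,2r,\dots,L\}$. A path from $\Lambda_n$ to $\partial\Lambda_L$ visits $\partial\Lambda_\ell$. By \eqref{exit} and Lemma~\ref{FKG}, there is a center $v_\ell\in\partial\Lambda_\ell$ whose cell is visited by time $\tau$ with probability at least $1-\epsilon'$. The same holds for each image of $v_\ell$ under a permutation or a change of signs of the coordinates. For every $i$ and each sign, two of these images add up to $\pm2\ell e_i$.

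Let $\mathcal A$ be the following event for the environment. For every center $x$, every $\ell$ and every image $v$ of $v_\ell$, the process started from a seed at $x$ and restricted to $x+\Lambda_L$ visits $x+v+\Lambda_r$ by time $\tau$ with $P_\omega$-probability at least $1/2$. By Markov's inequality, $\P(\mathcal A^c)\le C_m\epsilon'$, where $C_m$ depends only on $m$ and $d$.

On $\mathcal A$, we can go from a center $x$ to a center $x+v$ in three moves: create a seed at $x$, reach the cell of $x+v$, and go to its center. By \eqref{short}, the cost of this step in $\Lambda_{4L}$ is at most
$$C'+4\|M\|_p+M,$$
where $C'$ does not depend on $r$. Two such steps realize any displacement $\pm2\ell e_i$ inside $\Lambda_L$. Any two points of $\Lambda_L$ can therefore be joined by at most $2d$ steps and $d+2$ moves inside single cells. The latter handle the two endpoints and the parity of each coordinate. With $C_d$ denoting constants that depend only on $d$, we obtain
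\begin{equation}\label{good}
D(L)\le C_d\big(C'+\|M\|_p+M\big)\qquad\text{on }\mathcal A.
\end{equation}

On $\mathcal A^c$, we move from cell to cell instead. Let
$$M'=\max\big\{\min(D_x,D_z):\ x,z\text{ centers},\ \|x-z\|_\infty>9r\big\}.$$
At most $10^d$ centers have $D_x>M'$. A monotone path of neighboring centers then gives, in every environment,
\begin{equation}\label{crude}
D(L)\le C_d(M+mM').
\end{equation}
The variables $D_x$ and $D_z$ are independent when $\|x-z\|_\infty>9r$. Hence
$$\P(M'>s)\le N^2\big(A(r)/s\big)^{2p}\qquad\text{for all }s>0,$$
and so $\|M'\|_{3p/2}\le C_{m,p}A(r)$. By H\"older's inequality,
$$m\,\|\mathbf 1_{\mathcal A^c}M'\|_p\le m\,(C_m\epsilon')^{1/(3p)}C_{m,p}A(r)\le A(r),$$
provided that $\epsilon$ is small enough in terms of $m$ and $p$. Combining this with \eqref{max}, \eqref{good} and \eqref{crude}, we get
$$A(mr)\le C_d\,(5m)^{d/p}A(r)+C_dC'\qquad\text{for every }r>n.$$
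Since $d/p\le\beta/2$, we can fix $m$ at the outset so that $C_d(5m)^{d/p}\le m^\beta/2$. Iterating from $r_0=n+1$ gives $A(m^kr_0)\le Cm^{\beta k}$, which proves the proposition.\qed

\subsection{Proof of Theorem~\ref{th2}}

By Proposition~\ref{block}, it is enough to prove the block condition. Suppose that it fails, and apply Proposition~\ref{alt} with $\beta=\alpha/4$. Set $\eta=\eta_0/10$.

By \eqref{act}, there are $c>0$ and arbitrarily large $L_1$ such that $T(\Lambda_{L_1})\ge\exp(L_1^\alpha)$ with probability at least $c$. Choose $L\in\{m^kr_0\}$ with $KL_1\le L\le mKL_1$, where $K$ is a large constant. The box $\Lambda_L$ contains many disjoint translates of $\Lambda_{L_1}$, so for a suitable $K$,
$$\P\big(T(\Lambda_L)\ge e^U\big)\ge1-\eta,\qquad\text{where }U=L_1^\alpha\ge(mK)^{-\alpha}L^\alpha.$$
Set $y=L^{\alpha/3}$ and $w=L^{\alpha/2}$. By Proposition~\ref{alt}, $\P(D(L)>y)\to0$ as $L_1\to\infty$.

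We first look for a state of the box that is created much faster than it dies. Let $z=z(\omega)\in\Lambda_L$ maximize the probability that the process started from $z$ and restricted to $\Lambda_L$ is alive at time $e^U$. Let $g(t)$ be the $P_\omega$-probability that this process is alive at time $t$. If $T(\Lambda_L)\ge e^U$, then $g(e^U)\ge1/(2|\Lambda_L|)$. With $t_j=\lceil e^{jw}\rceil$ and $j^*=\lfloor U/w\rfloor-2$, we then have
$$\sum_{j=1}^{j^*}\Big(1-\frac{g(t_{j+1})}{g(t_j)}\Big)\le\log(2|\Lambda_L|).$$
The right-hand side is $o(j^*)$. Averaging over $j$, we find for large $L$ a deterministic $j$ such that, with probability at least $1-2\eta$,
\begin{equation}\label{sound}
g(t_j)\ge\frac1{2|\Lambda_L|}\quad\text{and}\quad g(t_{j+1})\ge(1-\eta/2)\,g(t_j).
\end{equation}

Let $\G_0$ be the family of sets $A\subset\Lambda_L$ from which the process restricted to $\Lambda_L$ stays alive for a time $t_{j+1}-t_j$ with $P_\omega$-probability at least $1-\eta$. Define $\G_x$ by translation. Under \eqref{sound}, Markov's inequality shows that the process started from $z$, conditioned to be alive at time $t_j$, belongs to $\G_0$ at that time with probability at least $1/2$. So it belongs to $\G_0$ at time $t_j$ with probability at least $1/(4|\Lambda_L|)$. In particular, $\G_0\ne\varnothing$.

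For large $L$, with probability at least $1-5\eta$, both boxes $\Lambda_L$ and $Le_i+\Lambda_L$ satisfy \eqref{sound} and the bound $D(L)\le y$. Fix such an environment, and let $z'$ be the distinguished site of the second box. From any infected site of $\Lambda_L$, make the following trial:
\begin{itemize}
\item go to $Le_i$ and then to $z'$, at a total cost of at most $2y$;
\item keep $z'$ infected until an integer time, using \eqref{local};
\item let the process started from $z'$ run in $Le_i+\Lambda_L$ for a time $t_j$.
\end{itemize}
This trial stays in $\Lambda_{5L}$ and lasts at most $e^{2y}+2+t_j\le2t_j$. It produces a member of $\G_{Le_i}$ with probability at least
$$q=\frac{c(1)\,e^{-2y}}{4|\Lambda_L|}.$$

Now start from any $A\in\G_0$. With probability at least $1-\eta$, the process restricted to $\Lambda_L$ stays alive for a time $t_{j+1}-t_j$. In that case we can launch at least $e^w/3$ trials, at the multiples of $2t_j$. Since $qe^w\to\infty$, \eqref{trials} shows that the passage fails with probability at most $2\eta$ for large $L$, with $t^*=2t_{j+1}$. Therefore $\E f_{0,i}\le7\eta<\eta_0$ for $i=1,2$. The block condition holds, and this contradiction proves the theorem.\qed

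\medskip

The proof shows what a counterexample in dimension $d\ge2$ would have to look like. If the critical process survived, then for every $\alpha>0$, the logarithm of its lifetime in $\Lambda_L$ would be smaller than $L^\alpha$ with probability tending to one. Along a geometric sequence of scales, the same would hold for the cost of joining any two points of $\Lambda_L$. On the line, the comparison of lifetimes and crossing times can start from a large constant ratio, because the infection cannot avoid a prescribed site. We do not know a substitute for this fact in higher dimension.

\end{document}
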